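\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathbb X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fA}{\mathfrak A}
\newcommand{\un}{\mathbf 1}

\begin{document}

\title{On concentration of information\\ and the ideal glass transition\\ by random pinning in lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
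Freeze a random fraction $p$ of the spins of an equilibrium configuration. Cammarota and Biroli predicted that this can produce an ideal glass transition in three dimensions but not in two. We prove both statements in the class of finite-range lattice systems, hard constraints being allowed. For every $d\geq3$ we construct a shift-invariant model without disorder, whose Gibbs measure is unique and finitely dependent, with the following behaviour at $p=1/2$: the overlap jumps from almost $0$ to almost $1$, the entropy has a corner, the point-to-set length diverges like $(1/2-p)^{-1}$, and there are uncountably many pure states. For $d=2$ we show that no shift-invariant Markov field has such a transition. The main tool for $d\geq3$ is a Gaussian concentration bound for the information carried by the pinned spins.

\smallskip
\noindent{\footnotesize{\bf Keywords and phrases:} Gaussian concentration bound, random pinning, ideal glass transition, point-to-set correlations, self-dual codes, Peierls argument, conditional mixing.}
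\end{abstract}

\tableofcontents

\section{Introduction}

Draw a configuration from a Gibbs measure, pin each spin with probability $p$, and resample the other spins given the pinned ones. The \emph{overlap} is the probability that a resampled spin recovers its original value. For independent spins it does not depend on $p$. At the other extreme, take the uniform measure on a random subspace of dimension $N/2$ of $\F_2^N$. When $N$ is large, a typical unpinned spin is still uniform if $p<1/2$, and is determined if $p>1/2$. The overlap jumps, and the system freezes into a configuration with no visible order. This is the simplest example of an ideal glass transition.

Can the same thing happen on $\Zd$ with interactions of finite range? Whether ideal glass transitions exist in finite dimension is a basic question raised by the random first-order theory of glasses \cite{KTW,BB}. Cammarota and Biroli \cite{CB1,CB2} proposed random pinning as a way to reach such a transition in equilibrium. From mean-field and renormalization computations they predicted that it occurs in three dimensions and disappears in two. Field-theoretic arguments link the problem to the random-field Ising model \cite{FP,BCTT}. Simulations of three-dimensional liquids support the prediction \cite{KB,OKIM}, and simulations of planar plaquette models show only a crossover \cite{JB}. The transition is understood on sparse random graphs, where it is the decoding threshold of a linear code \cite{MMU}, and related computations exist in the Kac limit \cite{FM}. To our knowledge, it has not been established for any finite-range model on $\Zd$, nor excluded in general on $\Z^2$.

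The aim of this paper is to do both. For $d\geq3$ we construct a shift-invariant system of local parity constraints which is trivial before pinning: spins far enough apart are exactly independent. Under pinning it has a first-order transition at $p=1/2$ with the predicted features (Theorem \ref{thm:glass}). For $d=2$ we prove that the overlap of every shift-invariant Markov field is continuous in $p\in(0,1)$ (Theorem \ref{thm:plane}). The latter proof also applies to noisy observations, and gives the shift-invariant planar case of a conjecture of Rebeschini and van Handel \cite{RvH} on conditional mixing.

Our use of concentration is in the spirit of the work of Chazottes, Collet and Redig \cite{CCR}. They show how much follows from one concentration bound, expressed through the $\ell^2$ norm of the single-site oscillations. Such a bound needs no additivity, and it sees a region only through its cardinality. They apply it in particular to the information content of a pattern, whose fluctuations, of order $|\Lambda|^{1/2}$, have to be weighed against a boundary term of order $|\partial\Lambda|$. We regard the information content as a function of the \emph{set of sites} on which the pattern is read, and make this comparison for all shapes at once. For $d\geq3$ the boundary term wins, and this stabilizes an amorphous state. For $d=2$ the two terms have the same order, and this destroys it.

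Several ideas are borrowed. Combining concentration with a Peierls map which flips the disorder is the method of Ding and Zhuang \cite{DZ} for the random-field Ising model, and it rests on the coarse-graining of Fisher, Fr\"ohlich and Spencer \cite{FFS}. Here the role of the spin flip is played by duality of linear codes, which exchanges pinned and unpinned sites. The role of the energy gain is played by a first-moment estimate on ranks (Lemma \ref{lem:gain}). Our model is a normal realization in the sense of Forney \cite{Fo}, and its choice was guided by the Ising description of random tensor networks \cite{HNQ}. The planar argument adapts that of Aizenman and Wehr \cite{AW}. Corollary \ref{cor:sandwich} is a variant of a known consequence of amenability, see \cite{EM}.

The paper is organized as follows. Section \ref{sec:setting} defines the transition, Section \ref{sec:conc} contains the concentration bounds, and Section \ref{sec:surface} a general surface-order estimate. The model is built in Section \ref{sec:model}. The two main theorems are stated and proved in Sections \ref{sec:glass} and \ref{sec:plane}.

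\section{Setting}\label{sec:setting}

\subsection{Configurations and Markov fields}

Let $S$ be a finite set and $\Lambda_L=\{-L,\dots,L\}^d$. For a finite $A\subset\Zd$, we write $\partial A$ for the set of nearest-neighbour edges with exactly one endpoint in $A$. A \emph{Markov field} is a shift-invariant probability measure $\mu$ on $S^{\Zd}$ for which there is $r<\infty$ with the following property: for every finite $\Lambda$, the conditional law of $\sigma_\Lambda$ given $\sigma_{\Lambda^c}$ depends only on the spins within distance $r$ of $\Lambda$. This includes all shift-invariant Gibbs measures of finite-range potentials, with or without hard constraints. Shannon entropy and mutual information are denoted by $H$ and $I$.

\subsection{Pinning and overlaps}

Let $\sigma$ have law $\mu$. A \emph{channel} is a stochastic matrix $W$ from $S$ to a finite set. Given $\sigma$, it produces independent observations $Y_x$, $x\in\Zd$, with laws $W(\cdot|\sigma_x)$. We call $W$ \emph{admissible} if its rows are linearly independent and some output symbol $*$ has $W(*|a)>0$ for all $a\in S$.

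The main example is \emph{pinning at density} $p\in(0,1)$. Each site belongs to a set $R$ independently with probability $p$. We put $Y_x=\sigma_x$ on $R$, and $Y_x=*$ on the set $U=R^c$ of unpinned sites.

For a $\sigma$-algebra $\mathcal F$, let
\[
\mathsf q_x(\mathcal F)=\E\sum_{a\in S}\Pp(\sigma_x=a\,|\,\mathcal F)^2 .
\]
This is the probability that $\sigma_x$ is unchanged when resampled given $\mathcal F$. It increases with $\mathcal F$. Let $\cY_x$ be generated by $(Y_z)_{z\neq x}$, and define
\[
q_-=\mathsf q_0(\cY_0),\qquad
q_L=\mathsf q_0(\cY_0,\sigma_{\Lambda_L^c}),\qquad
q_+=\lim_{L\to\infty}q_L\ \geq\ q_- .
\]
Thus $q_-$ is the overlap, and $q_L$ is the overlap at the centre of a cavity whose exterior is frozen. For pinning, these are nondecreasing functions of $p$. The \emph{point-to-set length} \cite{BB,MS} and the \emph{entropy} of the pinned system are
\[
\xi(p)=\inf\{L: q_L(p)\leq 1/2\},\qquad
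\mathsf s(p)=\lim_{L\to\infty}\frac{H(\sigma_{\Lambda_L}|Y_{\Lambda_L})}{|\Lambda_L|}.
\]
The limit exists by subadditivity.

\begin{definition}
A Markov field has an \emph{ideal glass transition} at $p\in(0,1)$ if $q_-(p)<q_+(p)$.
\end{definition}

In words, a typical boundary condition at infinite distance still influences the origin. Corollary \ref{cor:sandwich} shows that this is equivalent to a jump of the overlap at $p$.

\section{Concentration bounds and their consequences}\label{sec:conc}

\subsection{Gaussian concentration bound}

For a function $F$ of finitely many variables, let $\delta_i(F)$ be the largest change of $F$ caused by changing the $i$-th variable, and let $\|\underline\delta(F)\|_2^2=\sum_i\delta_i(F)^2$. We need the Gaussian concentration bound of \cite{CCR} only for independent variables, where it is McDiarmid's inequality \cite{McD}:
\begin{equation}\label{eq:gcb}
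\Pp\big(|F-\E F|\geq t\big)\leq 2\exp\left(-\frac{2t^2}{\|\underline\delta(F)\|_2^2}\right),\qquad t>0 .
\end{equation}

\subsection{A bound for all shapes at once}

Let $\fA$ be the family of finite connected sets $A\ni0$ with connected complement, and let $\fA_M=\{A\in\fA:|\partial A|=M\}$. The next lemma is the estimate of \cite{FFS}, in the form needed for the method of \cite{DZ}. We recall its proof. The constants $c,C>0$ depend only on $d$.

\begin{lemma}\label{lem:chain}
Let $d\geq3$. Then $|\fA_M|\leq e^{CM}$. Moreover, let $(Z_A)$ be random variables indexed by the finite subsets of $\Zd$, with $Z_\emptyset=0$ and
\[
\Pp\big(|Z_A-Z_{A'}|\geq t\big)\leq2\exp\left(-\frac{t^2}{\tau^2|A\triangle A'|}\right)
\]
for some $\tau>0$ and all $A\neq A'$, $t>0$. Then, for $\lambda\geq C$,
\[
\Pp\big(\exists A\in\fA:\ |Z_A|\geq\lambda\tau|\partial A|\big)\leq e^{-c\lambda^2}.
\]
\end{lemma}

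\begin{proof}
For $A\in\fA_M$, let $A_j$ be the union of the dyadic cubes of side $2^j$ in which $A$ has density at least $1/2$. Thus $A_0=A$. If $D$ is such a cube, or the union of two adjacent ones, the isoperimetric inequality in $D$ shows that $D$ contains at least $c\,2^{-j}\min(|D\cap A|,|D\setminus A|)$ edges of $\partial A$. Hence $|A\triangle A_j|\leq C2^jM$. For the same reason, there are at most $M_j=\lfloor CM2^{-j(d-1)}\rfloor$ adjacent pairs of cubes with exactly one member in $A_j$, and each such pair meets $\partial A$. These pairs determine $A_j$. In particular $A_j=\emptyset$ unless $2^j\leq CM^{1/2}$.

The set $\partial A$ lies within distance $M$ of the origin, and it is connected if edges on a common unit square are declared adjacent \cite{Ti}. The pairs can therefore be listed along a path of length at most $CM$ which starts at $0$. When $M_j\geq1$, counting the increments of this list shows that $A_j$ takes at most
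\[
(CM/M_j)^{dM_j}\leq\exp\big(C(j+1)M2^{-j(d-1)}\big)
\]
values. The case $j=0$ is the first claim.

If $|Z_A|\geq\lambda\tau M$, then $|Z_{A_j}-Z_{A_{j+1}}|\geq\lambda\tau M/(2(j+1)^2)$ for some $j$ with $2^j\leq CM^{1/2}$. For given $M$ and $j$, the probability that this happens for some $A\in\fA_M$ is at most
\[
2\exp\Big(C(j+1)M2^{-j(d-1)}-c\lambda^2M2^{-j}(j+1)^{-4}\Big).
\]
Since $d\geq3$, for large $\lambda$ this is at most $2\exp(-c\lambda^2M^{1/3})$. We conclude by summing over $j$ and $M$.
\end{proof}

\section{Markov fields under observation}\label{sec:surface}

Fix a Markov field, in any dimension, and an admissible channel $W$. Choose $\kappa>0$ such that $\|\pi W\|_1^2\geq8\kappa\|\pi\|_2^2$ for all $\pi\in\mathbb R^S$. Let $\Lambda=\Lambda_L$ with $L\geq1$. Denote by $\Pp_u$ the law of $(\sigma,Y)$ after each $Y_x$, $x\in\Lambda$, has been independently overwritten by $*$ with probability $u$. Let $q_{x,u}$ be the value of $\mathsf q_x(\cY_x,\sigma_{\Lambda^c})$ under $\Pp_u$.

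\begin{lemma}\label{lem:surface}
There is $C=C(d,r,S)$ such that, for $0\leq s\leq1/2$,
\[
\kappa\int_0^s\sum_{x\in\Lambda}(q_{x,u}-q_-)\,\mathrm du\leq CL^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the restriction of $\sigma$ to $\Lambda_{L+r}\setminus\Lambda_L$, and let $J=H(\Gamma|Y)$. Then $0\leq J\leq CL^{d-1}$. Let the overwriting probability $u_x$ depend on the site for a moment. The function $J$ is continuous on $[0,1]^\Lambda$ and continuously differentiable in the interior. It is concave in each $u_x$, because conditional entropy is concave in the joint law. Therefore
\[
\partial_{u_x}J\ \geq\ J|_{u_x=1}-J\ =\ I(\Gamma;Y_x|\cY_x).
\]
Now set all $u_x$ equal to $u\leq1/2$. Let $\pi^+$ and $\pi^-$ be the conditional laws of $\sigma_x$ given $(\cY_x,\Gamma)$ and given $\cY_x$. By Pinsker's inequality,
\[
I(\Gamma;Y_x|\cY_x)\geq\frac{(1-u)^2}2\,\E_u\|(\pi^+-\pi^-)W\|_1^2
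\geq\kappa\big(\E_u\|\pi^+\|_2^2-\E_u\|\pi^-\|_2^2\big).
\]
The Markov property gives $\E_u\|\pi^+\|_2^2=q_{x,u}$. Overwriting can only lose information, so $\E_u\|\pi^-\|_2^2\leq q_-$. It remains to sum over $x$ and integrate.
\end{proof}

\begin{corollary}\label{cor:sandwich}
For pinning and $0<p<p'<1$,
\begin{equation}\label{eq:sandwich}
q_{2L}(p)\leq q_-(p')+\frac{C}{p'^2(p'-p)L}.
\end{equation}
In particular $q_+(p)\leq q_-(p')$, and the ideal glass transitions are exactly the discontinuities of $q_-$ in $(0,1)$. There are at most countably many.
\end{corollary}

\begin{proof}
Apply the lemma to pinning at density $p'$, with $\kappa=p'^2/8$ and $s=(p'-p)/2$. For $u\leq s$ the density of pins in $\Lambda$ is at least $p$, and $\Lambda\subset x+\Lambda_{2L}$ for $x\in\Lambda$. Hence $q_{x,u}\geq q_{2L}(p)$, which gives \eqref{eq:sandwich}. It follows that $q_-$ jumps wherever $q_-<q_+$.

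Conversely, $q_-$ is a supremum of polynomials in $p$, by martingale convergence, and $q_+=\inf_Lq_L$ is an infimum of polynomials. So $q_-$ is lower semicontinuous and $q_+$ is upper semicontinuous. Since $q_-\leq q_+$, both are continuous wherever they agree.
\end{proof}

\section{A self-dual model}\label{sec:model}

In this section and the next, $d\geq3$, and $\F$ is a finite field of characteristic $2$ with $Q\geq20d$ elements. We fix a large integer $b$ and put
\[
P=\{0,\dots,b-1\}^d,\qquad n=b^d,\qquad k=\lfloor n^{2/3}\rfloor,\qquad m=n+2dk .
\]
What matters is that $\sqrt n\ll k\ll n$. All statements are for $b$ large enough, and the constants $c>0$ do not depend on $b$. Dimensions are taken over $\F$.

\subsection{The local code}

Let $G=\F^2$, with the symplectic form $\langle g,g'\rangle=g_1g_2'+g_2g_1'$. On powers of $G$ we sum this form over the coordinates. A subspace $\cC\subset G^m$ is \emph{Lagrangian} if $\cC^\perp=\cC$, in which case $\dim\cC=m$. We write elements of $G^m$ as $(w,y)$, with $w\in G^P$ and $y\in G^{2dk}$. For $U\subset P$, let $G^U$ be the space of the $w$ supported in $U$. Call $U$ \emph{balanced} if $\big|2|U|-n\big|\leq k/25$. By \eqref{eq:gcb}, a uniformly random $U$ is balanced with probability at least $1-e^{-cn^{1/3}}$.

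\begin{lemma}\label{lem:code}
There is a Lagrangian $\cC\subset G^m$ such that, for every $y\in G^{2dk}$ and for $U$ a uniformly random subset of $P$,
\begin{equation}\label{eq:code}
\Pp\big(U\text{ is balanced and }\exists w\in G^U:\ (w,y)\in\cC\setminus\{0\}\big)\leq2Q^{-2dk+k/25}.
\end{equation}
Moreover, on $\cC$ the map $(w,y)\mapsto w$ is injective and the map $(w,y)\mapsto y$ is onto $G^{2dk}$.
\end{lemma}

\begin{proof}
Choose $\cC$ uniformly among the Lagrangian subspaces. By symmetry, a vector $z\neq0$ belongs to $\cC$ with probability $\alpha=1/(Q^m+1)$. Given this, $\cC/\F z$ is a uniform Lagrangian of $z^\perp/\F z$. Thus, for linearly independent $z,z'$,
\[
\Pp(z,z'\in\cC)=\frac{\alpha\,\un_{\{\langle z,z'\rangle=0\}}}{Q^{m-1}+1}
\leq\alpha^2Q\,\un_{\{\langle z,z'\rangle=0\}}
=\alpha^2\sum_\chi\chi(\langle z,z'\rangle),
\]
where $\chi$ runs over the additive characters of $\F$.

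Fix $y$. Put $f(w)=\Pp(U\text{ balanced},\,w\in G^U)$, except that $f(0)=0$ if $y=0$. The left side of \eqref{eq:code} is at most $N_y=\sum_wf(w)\un_{\{(w,y)\in\cC\}}$, and
\[
\E N_y=\alpha\sum_wf(w)\leq Q^{-m}Q^{n+k/25}=Q^{-2dk+k/25}.
\]
We have $\langle(w,y),(w',y)\rangle=\langle w,w'\rangle$. For $\chi\neq1$, the matrix $\chi(\langle w,w'\rangle)$ is $Q^n$ times a unitary matrix. Linearly dependent pairs contribute at most $Q\alpha\|f\|_2^2$ to $\E N_y^2$. Hence
\[
\operatorname{Var}N_y\leq\big(Q\alpha+\alpha^2Q^{n+1}\big)\|f\|_2^2\leq2Q^{1-n}\|f\|_2^2 .
\]
Let $U'$ be an independent copy of $U$. By \eqref{eq:gcb}, $|U\cap U'|>n/3$ has probability at most $2e^{-n/72}$, so
\[
Q^{-n}\|f\|_2^2\leq\E\big[Q^{2|U\cap U'|-n};\,U\text{ balanced}\big]
\leq Q^{-n/3}+2Q^{k/25}e^{-n/72}\leq e^{-cn}.
\]
There are $Q^{4dk}$ values of $y$. By Chebyshev's inequality, the probability that $N_y>\E N_y+Q^{-2dk}$ for one of them is at most $2Q^{8dk+1}e^{-cn}<1$. This proves \eqref{eq:code}.

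If $(0,y)\in\cC$ with $y\neq0$, the left side of \eqref{eq:code} would be close to $1$. This gives injectivity. A vector $y$ orthogonal to the image of the second map satisfies $(0,y)\in\cC^\perp=\cC$, so $y=0$. This gives surjectivity.
\end{proof}

We fix one such $\cC$. From now on it is deterministic, and the same everywhere.

\subsection{The Markov field}

Tile $\Zd$ by the \emph{cells} $bv+P$, $v\in\Zd$. We identify a cell with its index $v$, so the cells form another copy of $\Zd$. Let $E_v$ be the set of the $2d$ edges at $v$ in this copy, listed by direction. For $w\in G^{\Zd}$, let $w_v\in G^P$ be the content of cell $v$. Define $\X_0$ as the set of $w$ for which there are edge variables $y_e\in G^k$ with
\begin{equation}\label{eq:constraint}
(w_v,y_{E_v})\in\cC\quad\text{for every cell }v .
\end{equation}
By Lemma \ref{lem:code}, $y_{E_v}$ is a linear function of $w_v$. So $\X_0$ is a compact group, defined by linear constraints on single cells and on pairs of adjacent cells. By the same lemma, its Haar measure is obtained by taking the $y_e$ independent and uniform, and then each $w_v$ uniform subject to \eqref{eq:constraint}. In particular this measure is finitely dependent, and the finitely supported elements are dense in $\X_0$.

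The group $\X_0$ is only periodic. To make it shift invariant, we superpose its $n$ translates by the vectors of $P$, which we call \emph{layers}. Given a site $x$ and $j\in P$, there is exactly one layer in which $x$ has position $j$ in its cell. Let $\sigma_x(j)$ be the symbol of that layer at $x$. This identifies the product of the layers with a shift-invariant compact group
\[
\X\subset S^{\Zd},\qquad S=G^P,
\]
defined by finite-range constraints. Let $\mu$ be its Haar measure.

A \emph{Gibbs measure} on $\X$ is a probability measure whose conditional law in each finite set, given the exterior, is uniform on the allowed patterns. Equivalently, it is invariant under addition of finitely supported elements of $\X$. These are dense, so $\mu$ is the only Gibbs measure. It is a finitely dependent Markov field. Gibbs measures of the \emph{pinned system} are defined in the same way on $\{\omega\in\X:\omega_R=\sigma_R\}$.

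\subsection{Duality}

We return to the layer $\X_0$. For a set of sites $U$, let $U_v\subset P$ be its trace on cell $v$. For a finite set of cells $A$, let $\cV_A(U)$ be the space of families
\[
\big((w_v)_{v\in A},(y_e)_{e\cap A\neq\emptyset}\big)\quad\text{with}\quad w_v\in G^{U_v},\ \ (w_v,y_{E_v})\in\cC\quad(v\in A).
\]
Let $\cK_A(U)$ be the subspace on which $y_e=0$ for $e\in\partial A$. Put
\[
\rho_A(U)=\dim\cK_A(U),\quad t_A(U)=\dim\cV_A(U)-\rho_A(U),\quad h_A(U)=\sum_{v\in A}(2|U_v|-n).
\]
Given the pinned symbols in $A$, the configuration in $A$ is uniform on a coset of $\cV_A(U)$. If the exterior is given as well, it is uniform on a coset of $\cK_A(U)$. So $\rho_A(U)\log Q$ is the information that is still missing in the cavity $A$.

\begin{lemma}\label{lem:dual}
We have $\ \dim\cV_A(U)=k|\partial A|+h_A(U)+\rho_A(U^c)$.
\end{lemma}

\begin{proof}
In $(G^m)^A$, each edge inside $A$ has two copies. Let $D$ be the subspace on which the two copies agree and $w_v\in G^{U_v}$ for all $v\in A$. There are $d|A|+|\partial A|/2$ edges meeting $A$, so $\dim D=m|A|+h_A(U)+k|\partial A|$. In characteristic $2$, $D^\perp$ is the subspace on which the two copies agree, the boundary edges vanish, and $w_v\in G^{P\setminus U_v}$. Thus $\cC^A\cap D=\cV_A(U)$ and $(\cC^A+D)^\perp=\cC^A\cap D^\perp=\cK_A(U^c)$. It follows that
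\[
\dim\cV_A(U)=m|A|+\dim D-\big(2m|A|-\rho_A(U^c)\big).\qedhere
\]
\end{proof}

\section{Application 1: An ideal glass transition for $d\geq3$}\label{sec:glass}

\subsection{The result}

\begin{theorem}\label{thm:glass}
Let $d\geq3$ and $0<\epsilon<1/4$. For $b$ large enough, the Markov field $\mu$ of Section \ref{sec:model} has an ideal glass transition at $p=1/2$. More precisely:
\begin{itemize}
\item[\textup{(a)}] $q_-(1/2)\leq\epsilon$ and $q_+(1/2)\geq1-\epsilon$. Both $q_-$ and $q_+$ are at most $\epsilon$ for $p<1/2$, and at least $1-\epsilon$ for $p>1/2$.
\item[\textup{(b)}] As $p\uparrow1/2$, the product $(1/2-p)\,\xi(p)$ stays between two positive constants.
\item[\textup{(c)}] The difference quotients of $\mathsf s$ are at most $-(1-\epsilon)\log|S|$ on $(0,1/2]$, and at least $-\epsilon\log|S|$ on $[1/2,1)$.
\item[\textup{(d)}] At $p=1/2$, almost surely, the pinned system has uncountably many extremal Gibbs measures, and $\Pp(\sigma\in\cdot\,|Y)$ is a non-atomic mixture of them. For all but countably many $p$, it almost surely has a unique Gibbs measure.
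\end{itemize}
\end{theorem}

The proof is a Peierls argument for the regions which can still be rearranged. We first show that such a region $A$ has $t_A\geq\frac32k|\partial A|$. Duality and concentration then show that this is unlikely for any region around the origin.

\subsection{The cost of a contour}

In this subsection and the next, each site belongs to $U$ independently with probability $1/2+\gamma$, where $0\leq\gamma\leq1/(4n)$. The law of $U_v$ then has density at most $2$ with respect to the uniform law.

Call a cell $v$ \emph{good} if $U_v$ is balanced and there is no $w\in G^{U_v}\setminus\{0\}$ with $(w,0)\in\cC$. By \eqref{eq:code} with $y=0$, a cell is good with probability at least $1-e^{-cn^{1/3}}$. By \eqref{eq:code} again, for every $y\neq0$,
\begin{equation}\label{eq:spread}
\Pp\big(\exists w\in G^{U_v}:(w,y)\in\cC\ \big|\ v\text{ good}\big)\leq Q^{-a},\qquad a=2dk-\frac{2k}{25}.
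\end{equation}
A \emph{boundary cell} of $A$ is a cell of $A$ incident to $\partial A$. Call $A$ \emph{mobile} if, for each boundary cell $v$, some element of $\cK_A(U)$ has $y_{E_v}\neq0$.

\begin{lemma}\label{lem:gain}
For every finite set of cells $A$ with $|\partial A|=M$,
\[
\Pp\big(A\text{ is mobile and }t_A(U)<\tfrac32kM\big)\leq e^{-cn^{1/3}M}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the set of good boundary cells, so that $|B|\leq M$. The cells are independent. Hence, outside an event of probability $2^Me^{-cn^{1/3}M/(20d)}$, fewer than $M/(20d)$ boundary cells are not good. Then at least $9M/10$ edges of $\partial A$ are incident to $B$. Condition on such a $B$ and on $(U_v)_{v\notin B}$. The $U_v$, $v\in B$, are now independent, each conditioned to be good.

Let $V$ be the space of families $((w_v)_{v\in A\setminus B},(y_e)_{e\cap A\neq\emptyset})$ which vanish on $\partial A$ and satisfy $w_v\in G^{U_v}$ and $(w_v,y_{E_v})\in\cC$ for $v\in A\setminus B$. This space is fixed by the conditioning. At a good cell, $w_v\in G^{U_v}$ is determined by $y_{E_v}$, so we may view $\cK_A(U)$ as a subspace of $V$.

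For $z\in V$, let $\ell(z)$ be the number of $v\in B$ with $y_{E_v}\neq0$. By \eqref{eq:spread}, $z$ belongs to $\cK_A(U)$ with probability at most $Q^{-a\ell(z)}$. Therefore
\[
\mathcal N=\sum_{z\in\cK_A(U)}Q^{a\ell(z)}
\]
has mean at most $|V|$. Outside an event of probability $Q^{-kM/25}$, we get $\mathcal N\leq|V|\,Q^{kM/25}$.

Suppose that this bound holds and that $A$ is mobile. For each $v\in B$, a uniform element of $\cK_A(U)$ has $y_{E_v}\neq0$ with probability at least $1-1/Q$. Jensen's inequality gives $\mathcal N\geq|\cK_A(U)|\,Q^{a(1-1/Q)|B|}$. Since $a/Q\leq k/10$, we obtain
\begin{equation}\label{eq:upper}
\rho_A(U)\leq\dim V-2dk|B|+\Big(\frac3{25}+\frac1{10}\Big)kM .
\end{equation}

To bound $\dim\cV_A(U)$ from below, start from $V$ and release the edges of $\partial A$ incident to $B$. Each adds $2k$ unknowns. Then add, for each $v\in B$, the $2|U_v|\geq n-k/25$ unknowns $w_v$ and the $m=n+2dk$ equations defining $\cC$. The solutions belong to $\cV_A(U)$, so
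\begin{equation}\label{eq:lower}
\dim\cV_A(U)\geq\dim V+\frac95kM-2dk|B|-\frac{kM}{25}.
\end{equation}
Subtracting \eqref{eq:upper} from \eqref{eq:lower} gives $t_A(U)\geq1.54\,kM$.
\end{proof}

\subsection{The Peierls argument}

\begin{proposition}\label{prop:peierls}
Let $\Lambda=\Lambda_L$, viewed as a set of cells, and let $0\leq\gamma\leq\frac1{4n(2L+1)}$. With probability at least $1-e^{-cn^{1/3}}$, every element of $\cK_\Lambda(U)$ has $w_0=0$. The constant $c$ does not depend on $L$.
\end{proposition}

\begin{proof}
\emph{First step: concentration.} Let $(\zeta_x)$ be independent and uniform on $[0,1]$, and take $U=\{x:\zeta_x\leq1/2+\gamma\}$. Consider
\[
\Psi(U)=\rho_\Lambda(U)-\sum_{v\in\Lambda}|U_v| .
\]
Adding one site to $U$ increases $\rho_\Lambda$ by $0$, $1$ or $2$. So all single-site oscillations of $\Psi$ are at most $1$.

For a finite set of cells $A$, let $U^A$ be obtained from $U$ by taking the complement in the cells of $A$. Let $\widetilde U^A$ be obtained instead by replacing $\zeta_x$ with $1-\zeta_x$ in these cells. The two sets differ at the sites of these cells where $|\zeta_x-1/2|\leq\gamma$. Let $e_A$ be the number of such sites, and put
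\[
Z_A=\Psi(\widetilde U^A)-\Psi(U)+e_A-2\gamma n|A| .
\]
Then
\begin{equation}\label{eq:Z}
\Psi(U^A)-\Psi(U)\leq Z_A+2\gamma n|A| .
\end{equation}

Condition on the $\zeta_x$ outside the cells of $A\triangle A'$. The sets $\widetilde U^A$ and $\widetilde U^{A'}$ have the same conditional law, so $Z_A-Z_{A'}$ has conditional mean zero. It is a function of $n|A\triangle A'|$ independent variables, with oscillations at most $3$. By \eqref{eq:gcb}, Lemma \ref{lem:chain} applies with $\tau=3\sqrt n$. We take $\lambda=k/(12\sqrt n)$, which is of order $n^{1/6}$.

We also sum the bound of Lemma \ref{lem:gain} over $\fA$, using $|\fA_M|\leq e^{CM}$. Altogether, with probability at least $1-e^{-cn^{1/3}}$:
\begin{itemize}
\item[(i)] the cell $0$ is good;
\item[(ii)] $Z_A<k|\partial A|/4$ for all $A\in\fA$;
\item[(iii)] $t_A(U)\geq\frac32k|\partial A|$ for all mobile $A\in\fA$.
\end{itemize}

\emph{Second step: the contour.} Assume (i)--(iii), and suppose that some element of $\cK_\Lambda(U)$ has $w_0\neq0$. Extend the elements of $\cK_\Lambda(U)$ by zero. Call a cell $v$ \emph{active} if one of them has $y_{E_v}\neq0$. Active cells lie in $\Lambda$, and by (i) the cell $0$ is active.

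Let $A$ be the connected component of $0$ in the set of active cells, with its holes filled. Then $A\in\fA$ and $A\subset\Lambda$. Each edge of $\partial A$ joins an active cell of $A$ to an inactive cell. So all elements of $\cK_\Lambda(U)$ vanish on $\partial A$. It follows that $A$ is mobile and that
\[
\rho_\Lambda(U)=\rho_A(U)+\rho_{\Lambda\setminus A}(U).
\]
On the other hand, extension by zero gives $\rho_\Lambda(U^A)\geq\rho_A(U^c)+\rho_{\Lambda\setminus A}(U)$. By Lemma \ref{lem:dual} and (iii),
\[
\Psi(U^A)-\Psi(U)\geq h_A(U)+\rho_A(U^c)-\rho_A(U)=t_A(U)-k|\partial A|\geq\frac k2|\partial A| .
\]
Each line in the first coordinate direction which meets $A$ contains at most $2L+1$ of its cells and at least two edges of $\partial A$. Hence $2\gamma n|A|\leq|\partial A|/4$. Now \eqref{eq:Z} gives $Z_A\geq k|\partial A|/4$, which contradicts (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:glass}}

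Let $\X(U)$ be the group of elements of $\X$ supported in $U$, and $\X_f(U)$ the subgroup of those with finite support. We use two properties of the set $R\setminus\{0\}$.
\begin{itemize}
\item The origin is \emph{$L$-frozen} if all elements of $\X((U\cup\{0\})\cap\Lambda_L)$ vanish at $0$. In that case $\sigma_0$ is determined by $\cY_0$ and $\sigma_{\Lambda_L^c}$. It is \emph{frozen} if this holds for all $L$.
\item The origin is \emph{hidden} if $\sigma_0$ is uniform on $S$ given $\sigma_{R\setminus\{0\}}$.
\end{itemize}
The first property is increasing in $R$ and the second is decreasing. Put $\eta=2ne^{-cn^{1/3}}$, with $c$ from Proposition \ref{prop:peierls}, and take $b$ so large that $\eta+1/|S|\leq\epsilon$.

In each layer, the sites of $\Lambda_L$ are covered by the cube of cells of radius $L$ around the cell of the origin. We apply Proposition \ref{prop:peierls} to each of the $n$ layers. Conditioning on $0\in U$ costs a factor at most $2$, so
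\begin{equation}\label{eq:frozen}
\Pp(0\text{ is $L$-frozen})\geq1-\eta\qquad\text{for }\ p\geq\frac12-\frac1{4n(2L+1)} .
\end{equation}
These events decrease with $L$. Hence, for $p\geq1/2$, the origin is frozen with probability at least $1-\eta$.

Next let $p=1/2$. Fix a layer and a cube of cells $\Lambda$ around the origin, and write $R'=R\setminus\{0\}$. Given the symbols of this layer on $R'$ in the cells of $\Lambda$, the symbol at $0$ is uniform on an affine subspace of $G$. By Lemma \ref{lem:dual}, its dimension is
\[
\dim\cV_\Lambda(U\cup\{0\})-\dim\cV_\Lambda(U\setminus\{0\})
=2-\big(\rho_\Lambda(R'\cup\{0\})-\rho_\Lambda(R')\big).
\]
The set $R$ has the same law as $U$. By Proposition \ref{prop:peierls} and monotonicity in $\Lambda$, with probability at least $1-2e^{-cn^{1/3}}$, all elements of all the spaces $\cK_\Lambda(R'\cup\{0\})$ vanish at the site $0$. The dimension above is then $2$ for every $\Lambda$. Since the layers are independent, martingale convergence gives
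\begin{equation}\label{eq:hidden}
\Pp(0\text{ is hidden})\geq1-\eta\qquad\text{for }\ p\leq\frac12 .
\end{equation}

\emph{Proof of (a).} By \eqref{eq:frozen} and \eqref{eq:hidden}, $q_+(1/2)\geq1-\eta$ and $q_-(1/2)\leq\eta+1/|S|$. The rest follows from Corollary \ref{cor:sandwich}.

\emph{Proof of (b).} By \eqref{eq:frozen}, $q_L(p)>1/2$ as long as $4n(2L+1)(1/2-p)\leq1$. By \eqref{eq:sandwich} with $p'=1/2$, we have $q_{2L}(p)\leq1/2$ once $L(1/2-p)$ exceeds a constant which depends on the model.

\emph{Proof of (c).} Let $\Lambda=\Lambda_L$, now a set of sites. The entropy $H(\sigma_\Lambda|Y_\Lambda)$ is affine in the pinning probability of each site. The chain rule for entropy therefore gives
\[
-\frac{\mathrm d}{\mathrm dp}H(\sigma_\Lambda|Y_\Lambda)=\sum_{x\in\Lambda}H(\sigma_x|Y_{\Lambda\setminus\{x\}}).
\]
For $p\leq1/2$, each term is at least $(1-\eta)\log|S|$ by \eqref{eq:hidden}. The same identity holds with $\sigma_{\Lambda^c}$ added to all the conditionings. For $p\geq1/2$, each term is then at most $\eta\log|S|$ by \eqref{eq:frozen}. By the Markov property, this addition changes $H(\sigma_\Lambda|Y_\Lambda)$ by $O(L^{d-1})$. We integrate in $p$, divide by $|\Lambda|$, and let $L\to\infty$.

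\emph{Proof of (d).} The Gibbs measures of the pinned system are the probability measures on $\sigma+\X(U)$ invariant under $\X_f(U)$, or equivalently under its closure. The extremal ones are the Haar measures on the cosets of this closure. They are indexed by the compact group
\[
\mathcal G(U)=\X(U)\big/\overline{\X_f(U)},
\]
and $\Pp(\sigma\in\cdot\,|Y)$ is their mixture with respect to Haar measure on $\mathcal G(U)$. The order of $\mathcal G(U)$, as an element of $\mathbb N\cup\{\infty\}$, is a shift-invariant function of $U$. It is therefore almost surely constant.

Let $p=1/2$. With positive probability, the origin is unpinned, frozen and hidden. Pinning it then leaves $\X_f(U)$ unchanged and makes $\X(U)$ strictly smaller. Since pinning one site is an absolutely continuous change of the law of $U$, the constant cannot be finite. An infinite compact group is uncountable, and its Haar measure has no atoms.

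Finally, let $q_-(p)=q_+(p)$, which excludes at most countably many $p$. These two numbers are the expected inverse cardinalities of the projections at $0$ of $\X(U\cup\{0\})$ and of its subgroup $\X_f(U\cup\{0\})$. So the two projections agree almost surely. By shift invariance and absolute continuity, almost surely $\X(U')$ and $\X_f(U')$ have the same projection at every site, for every $U'$ which differs from $U$ at finitely many sites. Given $\omega\in\X(U)$ and a site $x$, we can thus subtract an element of $\X_f(U)$ to obtain an element of $\X(U\setminus\{x\})$. Repeating this over any finite set of sites shows that $\X_f(U)$ is dense in $\X(U)$. Hence $\mathcal G(U)$ is trivial. \qed

\begin{remark}
The model has hard constraints and a large spin space, and the proof uses its exact self-duality. We make no claim about strictly positive specifications, about specific glass-forming liquids, or about a transition reached by cooling without pinning.
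\end{remark}

\section{Application 2: Absence of a transition for $d=2$}\label{sec:plane}

In Section \ref{sec:glass}, the assumption $d\geq3$ entered only through Lemma \ref{lem:chain}. The next theorem shows that it cannot be removed, whatever the model.

\begin{theorem}\label{thm:plane}
For every Markov field on $\Z^2$ and every admissible channel, $q_-=q_+$. In particular, there is no ideal glass transition on $\Z^2$, and the overlap is a continuous function of the pinning density on $(0,1)$.
\end{theorem}

\begin{proof}
We use the notation of Section \ref{sec:surface}, with $N=|\Lambda_L|$. Under $\Pp_0$, let
\[
\theta_x=\lim_{L'\to\infty}\Pp_0\big(\sigma_x=\cdot\ \big|\ \cY_x,\sigma_{\Lambda_{L'}^c}\big),\qquad
g_x=2\theta_x(\sigma_x)-\|\theta_x\|_2^2 .
\]
The limit exists by backward martingale convergence, and it does not depend on the centre of the cubes. So $(g_x)$ is a bounded stationary field, and its mean is $q_+$.

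The measure $\Pp_u$ has a density $\varphi_u$ with respect to $\Pp_0$. With $\beta=\min_aW(*|a)>0$, a computation at each site gives
\[
\E_0[\varphi_u|\sigma]=1,\qquad\E_0\varphi_u^2\leq(1+u^2/\beta)^N\leq e^{u^2N/\beta}.
\]
The vector $\theta_x$ is measurable with respect to $(\cY_x,\sigma_{\Lambda_L^c})$. Hence, if $\pi^+$ is the conditional law of $\sigma_x$ given these data under $\Pp_u$,
\[
q_{x,u}-\E_ug_x=\E_u\|\pi^+-\theta_x\|_2^2\geq0 .
\]

By the mean ergodic theorem, $\bar g_L=N^{-1}\sum_{x\in\Lambda_L}g_x$ converges in $L^2(\Pp_0)$ to a shift-invariant function $\bar g$. The observations are generated from $\sigma$ and from an i.i.d.\ field independent of $\sigma$. That field is mixing, so $\bar g$ is a function of $\sigma$ alone. Thus $\E_u\bar g=\E_0\bar g=q_+$, and the Cauchy--Schwarz inequality gives
\[
\frac1N\sum_{x\in\Lambda_L}q_{x,u}\geq q_+-e^{u^2N/(2\beta)}\,\|\bar g_L-\bar g\|_{L^2(\Pp_0)} .
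\]
Fix $T>0$ and apply Lemma \ref{lem:surface} with $s=T/\sqrt N$. As $L\to\infty$,
\[
\kappa\,T\sqrt N\,\big(q_+-q_--o(1)\big)\leq CL .
\]
Since $\sqrt N=2L+1$, we get $\kappa T(q_+-q_-)\leq C$. As $T$ is arbitrary, $q_+=q_-$. Continuity follows from Corollary \ref{cor:sandwich}.
\end{proof}

\begin{corollary}
For every Markov field on $\Z^2$, every admissible channel, and every event $\mathcal A$ depending on finitely many spins,
\[
\lim_{L\to\infty}\E\,\big|\Pp(\mathcal A\,|\,Y,\sigma_{\Lambda_L^c})-\Pp(\mathcal A\,|\,Y)\big|=0 .
\]
\end{corollary}

\begin{proof}
Let $\mathcal A$ depend on the spins in a square $D$. Tile $\Z^2$ by translates of $D$, and regard each tile as one site. This gives a Markov field, observed through a tensor power of $W$, which is admissible. For this field, $q_L-q_-$ is the mean square distance between the two conditional laws of the spin at the origin. By Theorem \ref{thm:plane}, the conditional law of $\sigma_D$ given $(Y_{D^c},\sigma_{\Lambda_L^c})$ therefore converges in probability to its conditional law given $Y_{D^c}$. Bayes' formula allows us to add $Y_D$ to both conditionings.
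\end{proof}

\begin{remark}
This is the conditional mixing property of \cite{RvH}. It is conjectured there for mixing binary Markov fields observed through independent spin flips, with no assumption of shift invariance. That channel is admissible unless the flip probability is $0$, $1/2$ or $1$, and these cases are trivial. The corollary thus proves the conjecture for shift-invariant fields in the plane.
\end{remark}

\end{document}
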